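\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Tpoly}{T_{\rm poly}}
\newcommand{\grt}{\mathfrak{grt}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Col}{Col}

\begin{document}
\title{Low valence models for graph cohomology and polyvector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove S. Merkulov's conjecture that M. Kontsevich's graph complexes are quasi-isomorphic to quotients spanned by graphs with only three- and four-valent vertices. The same holds for graphs with legs and for arbitrary local coefficients. In particular, the graph classes in the stable cohomology of polyvector fields are determined by their values on cubic and quartic polyvector fields.
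\end{abstract}
\maketitle

\section{Introduction}
Let
\[
\Tpoly=\R[x^1,x^2,\dots,\xi_1,\xi_2,\dots],\qquad |x^i|=0,\quad |\xi_i|=1,
\]
be the Schouten algebra of polynomial polyvector fields in arbitrarily many variables, and let $\Tpoly^{\geq r}$ be the span of the monomials with at least $r$ factors. The cohomology of these Lie algebras is governed by M. Kontsevich's graph complex $\GC_2$. For an integer $d$, the complex $\GC_d$ consists of series of connected graphs without tadpoles whose vertices are at least trivalent. Its differential $\delta$ splits vertices. Up to degree shifts it depends only on the parity of $d$.

\begin{thm}[Kontsevich \cite{K}, Willwacher \cite{Wstable}]\label{thm:old}
The cohomology of $\Tpoly^{\geq2}$ with trivial coefficients, and that of $\Tpoly$ with coefficients in its completion, are up to degree shifts completed symmetric algebras. They are generated by $H(\GC_2)$, by the classes of loop graphs and, in the second case, by a rescaling class.
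\end{thm}

This leaves the problem of understanding $H(\GC_2)$. Its degree zero part is the Grothendieck--Teichm\"uller Lie algebra $\grt_1$ \cite{Wgrt}, now known to be free \cite{O,WDD}. No description of the whole cohomology is available.

The definition of $\GC_d$ involves vertices of every valence, which correspond to polyvector fields of every polynomial degree. S. Merkulov conjectured that the two lowest valences suffice, see \cite{BW,An}. The conjecture has been tested by computer in low loop orders \cite{BW}, and A. Andersson recently found low valence representatives for the wheel classes \cite{An}. We prove it in general.

Let $I_d\subset\GC_d$ be the subcomplex formed, in each loop order, by the span of the graphs having a vertex of valence at least five and of the differentials of such graphs.

\begin{thm}\label{thm:main}
For every $d$ the projection $\GC_d\to\GC_d/I_d$ is a quasi-isomorphism.

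Dually, every graph homology class is represented by a linear combination of graphs with only three- and four-valent vertices. If such a cycle is a boundary, then it is the boundary of a chain of the same kind.
\end{thm}

The quotient $\GC_d/I_d$ has a simple presentation. It is spanned by graphs with three- and four-valent vertices, subject to two local relations:
\begin{itemize}
\item the sum of the ten splittings of a five-valent vertex is zero;
\item the sum of the ten splittings of a six-valent vertex into two four-valent ones is zero.
\end{itemize}
The differential replaces a four-valent vertex by its three splittings.

Theorem \ref{thm:main} is a special case of the next statement. Let $\G_{g,N}(V)$ be the chain complex of graphs of loop order $g$ with legs labelled by a finite set $N$, with coefficients in a local system $V$. The differential $\partial$ contracts edges, see section \ref{sec:rec}. Let $\M_{g,N}(V)$ be the subcomplex of those chains $x$ for which both $x$ and $\partial x$ involve only vertices of valence three and four.

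\begin{thm}\label{thm:general}
For all $g$, $N$ and $V$, the inclusion $\M_{g,N}(V)\to\G_{g,N}(V)$ is a quasi-isomorphism.
\end{thm}

For polyvector fields this has the following consequence.

\begin{thm}\label{thm:poly}
\begin{enumerate}
\item Let $\gamma\in\GC_2$ be a cocycle. If the associated Chevalley cocycle of $\Tpoly$ vanishes whenever each argument is cubic or quartic, then $\gamma$ is exact.
\item The Chevalley chain complex of $\Tpoly^{\geq3}$ is quasi-isomorphic to its subcomplex of chains $x$ such that $x$ and $\partial x$ involve only cubic and quartic polyvector fields.
\end{enumerate}
\end{thm}

\begin{rem}
A graph in $\GC_2$ with $v$ vertices and $e$ edges has degree $2v-2-e$. Hence the degree $k$ part of $\GC_2/I_2$ is spanned by graphs with exactly $2k+4$ trivalent vertices, whatever the loop order. For $k=0$ we may put an external leg on each trivalent vertex. Thus every element of the graded dual of $\grt_1$ is represented by a combination of four-point Feynman graphs of $\phi^4$ theory.
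\end{rem}

\begin{rem}
For $g\geq2$ the homology of $\G_{g,N}(\R)$ is the top weight cohomology of the moduli space $\mathcal M_{g,|N|}$ \cite{CGP}. By (anti)symmetrizing the legs one obtains the hairy graph complexes of embedding calculus, cf. \cite{TW}. Theorem \ref{thm:general} provides low valence models for all of these. We work over $\R$, but only use that the ground field has characteristic zero.
\end{rem}

The main step of the proof concerns graphs with legs in which every vertex has even valence. In section \ref{sec:even} we show that their homology is concentrated on four-valent graphs. To see this we regard an even graph as a graph with a nowhere vanishing flow modulo $2$. The set of all flows modulo $2$ is a local system, and section \ref{sec:van} gives a vanishing range valid for every local system. Odd vertices are then treated as extra legs, and graphs without legs are reached in section \ref{sec:proof} by a retraction.

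\section{Recollection: graph complexes with coefficients}\label{sec:rec}
Let $N$ be a finite set. A \emph{graph of type $(g,N)$} is a finite connected one-dimensional cell complex $\Gamma$ with first Betti number $g$, together with a bijection between $N$ and the univalent $0$-cells, which we call \emph{ends}. All other $0$-cells are called \emph{vertices} and must have valence at least three. The $1$-cells containing an end are the \emph{legs}, and the remaining ones are the \emph{edges}. Tadpoles and multiple edges are allowed.

We also allow the \emph{line}, which consists of one $1$-cell and two ends. Apart from the line, the types that occur are those with $2g-2+|N|>0$. For every graph,
\begin{equation}\label{equ:val}
\sum_w(\val(w)-2)=2g-2+|N|,
\end{equation}
where $w$ runs over the vertices.

\begin{defi}
Consider the groupoid whose objects are the finite connected one-dimensional complexes with first Betti number $g$ and with distinct points labelled by $N$. The morphisms are homotopy equivalences relative to $N$, taken up to homotopy relative to $N$. A \emph{local system} of type $(g,N)$ is a functor $V$ from this groupoid to vector spaces.
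\end{defi}

Writing $E(\Gamma)$ for the set of edges, we put
\[
\G_{g,N}(V)=\bigoplus_{\Gamma}\big(V(\Gamma)\otimes\det \R^{E(\Gamma)}\big)_{\Aut(\Gamma)},
\]
the sum being over isomorphism classes of graphs of type $(g,N)$. The differential $\partial$ is the signed sum of the contractions $\Gamma\to\Gamma/e$ of all edges $e$ that are not tadpoles. These maps are homotopy equivalences, so they act on $V$. \emph{From now on the degree of a graph is its number of vertices.} Thus $\partial$ has degree $-1$.

The complexes $\GC_d$ are recovered as follows, cf. \cite{CV,Wgrt}.
\begin{itemize}
\item For $V=\R$, a graph with two parallel edges is zero by symmetry. Hence $\partial$ preserves the number of tadpoles. The direct summand of $\G_{g,\emptyset}(\R)$ without tadpoles is dual to the $g$-loop part of $\GC_d$ for even $d$.
\item For $V=\det H_1(\Gamma;\R)$, a graph with a tadpole is zero by symmetry. The complex $\G_{g,\emptyset}(V)$ is dual to the $g$-loop part of $\GC_d$ for odd $d$.
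\end{itemize}

\subsection{The defect}
Define the \emph{defect} of a graph to be
\[
\sum_w\Big\lfloor\frac{\val(w)-3}{2}\Big\rfloor,
\]
and let $F_j\subset\G_{g,N}(V)$ be spanned by the graphs of defect at most $j$. Defect zero means that all valences are three or four, so that
\[
\M_{g,N}(V)=\{x\in F_0\mid \partial x\in F_0\}.
\]
Call a vertex \emph{odd} or \emph{even} according to its valence. We write $\partial=\partial_0+\partial_1$, where $\partial_1$ contracts the edges joining two odd vertices. Contraction merges vertices of valences $a$ and $b$ into one of valence $a+b-2$. Therefore:
\begin{itemize}
\item $\partial_0$ preserves the number of odd vertices and raises the defect by one;
\item $\partial_1$ lowers the number of odd vertices by two and preserves the defect.
\end{itemize}
In particular $\partial_0^2=0$, and $\M_{g,N}(V)$ is the kernel of $\partial_0$ on $F_0$.

\section{Families of graphs}\label{sec:van}
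\begin{defi}
A \emph{family} $\A$ is a set of isomorphism classes of graphs of one type, with the following property: if $\Gamma\to\Gamma'\to\Gamma''$ are sequences of edge contractions and $\Gamma,\Gamma''\in\A$, then $\Gamma'\in\A$.

The graphs in $\A$ span a subquotient complex $\A(V)$ of $\G_{g,N}(V)$, in which contractions leaving $\A$ are set to zero. We say that $\A$ \emph{vanishes below $m$} if $H_v(\A(V))=0$ for all $v<m$ and \emph{all} local systems $V$.
\end{defi}

We write $\G_{g,N}$ for the family of all graphs of type $(g,N)$. We will often label some parts of a graph and remove the labels by taking coinvariants of a finite group. Since this is an exact operation, it preserves vanishing ranges.

\begin{lemma}\label{lem:prod}
Let $\A_1,\dots,\A_r$ be families vanishing below $m_1,\dots,m_r$. Let $V$ be a functor on the product of the corresponding groupoids. Then the complex of tuples $(\Gamma_1,\dots,\Gamma_r)\in\A_1\times\dots\times\A_r$ with coefficients in $V$ has no homology in degrees less than $m_1+\dots+m_r$.
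\end{lemma}
\begin{proof}
Take first the homology with respect to contractions in $\Gamma_1$. It is zero in degrees less than $m_1$, and in each degree it is a functor on the product of the remaining groupoids. Now use induction on $r$ and the spectral sequence of the double complex.
\end{proof}

\subsection{Adding a point}
Let $\A$ be a family of type $(g,N)$. Let $P,S\subset N$ be disjoint subsets with $P\cup S\neq N$, and assume that no vertex of a graph in $\A$ carries two legs from $S$. Call a vertex, edge or leg \emph{free} unless it is a leg from $P\cup S$ or a vertex carrying a leg from $S$.

Let $Q$ be a nonempty finite set. For a point $x$ of $\Gamma$, let $\Gamma_x$ be obtained by attaching legs labelled by $Q$ at $x$. Define $\A^+$ to consist of the graphs $\Gamma_x$, where $\Gamma\in\A$ and $x$ is a free vertex or the midpoint of a free edge or leg. This is a family of type $(g,N\sqcup Q)$.

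\begin{lemma}\label{lem:point}
If $\A$ vanishes below $m$, then $\A^+$ vanishes below $m+1$.
\end{lemma}
\begin{proof}
If $\A$ consists of the line, then $m\leq0$ and the claim holds because graphs in $\A^+$ have a vertex. We exclude this case.

Let $V$ be a local system of type $(g,N\sqcup Q)$. Sliding the new legs along paths turns $x\mapsto V(\Gamma_x)$ into a local system $V_\Gamma$ on the space $\Gamma$. A homotopy equivalence $f\colon\Gamma\to\Gamma'$ relative to $N$ induces homotopy equivalences $\Gamma_x\to\Gamma'_{f(x)}$, and hence an isomorphism $V_\Gamma\cong f^*V_{\Gamma'}$. It follows that
\[
W(\Gamma)=H_1(\Gamma,N\setminus P;V_\Gamma)
\]
is a local system of type $(g,N)$. The corresponding group $H_0$ is zero, since $\Gamma$ is connected and $N\setminus P\neq\emptyset$.

Let $A_\Gamma\subset\Gamma$ be obtained by deleting the legs and ends from $P$. Let $B_\Gamma\subset A_\Gamma$ be the union of the ends from $N\setminus P$ and the closed legs from $S$. The free cells are exactly the cells of $A_\Gamma$ not in $B_\Gamma$. The closed legs from $S$ are disjoint, so $B_\Gamma$ deformation retracts to $N\setminus P$. Hence the cellular complex $C_\bullet(A_\Gamma,B_\Gamma;V_\Gamma)$ has homology $W(\Gamma)$, in degree one only.

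A graph in $\A^+$ determines $\Gamma$ and the cell containing $x$. Therefore
\[
\A^+(V)=\bigoplus_{\Gamma\in\A}\big(C_\bullet(A_\Gamma,B_\Gamma;V_\Gamma)\otimes\det\R^{E(\Gamma)}\big)_{\Aut(\Gamma)}.
\]
Here an ordering of the two halves of a subdivided edge corresponds to an orientation of that edge. The differential has two parts. Contracting a half of the subdivided cell moves $x$ to a vertex, and this is the cellular boundary. The other contractions act through the cellular maps $\Gamma\to\Gamma/e$. Taking homology with respect to the first part leaves $\A(W)$, shifted up by one degree.
\end{proof}

\subsection{The family of all graphs}
For constant coefficients, vanishing ranges of the following kind are well known \cite{Wgrt,CGP}. We need all local systems, so we include a proof.

\begin{prop}\label{prop:all}
Let $N\neq\emptyset$. The family $\G_{g,N}$ vanishes below $|N|-2$ if $g=0$, and below $g+|N|-1$ if $g\geq1$. In particular, for every type with $N\neq\emptyset$ it vanishes below
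\begin{equation}\label{equ:bound}
\max(g,\;g+|N|-2).
\end{equation}
\end{prop}
\begin{proof}
Taking $P=S=\emptyset$ and $Q=\{q\}$, we have $(\G_{g,N})^+=\G_{g,N\sqcup\{q\}}$. By Lemma \ref{lem:point}, the case $g=0$ follows from that of the line, and for $g\geq1$ it suffices to treat one leg. We argue by induction on $g$.

Let $u$ be the vertex carrying the leg. By a \emph{branch} we mean a connected component of $\Gamma\setminus\{u\}$ other than the leg. The graphs with at least two branches span an acyclic subcomplex, by Lemma \ref{lem:cut} in the Appendix. So we may pass to the quotient, which is spanned by the graphs with one branch.

Filter this quotient by the valence $j+1$ of $u$, where $j\geq2$. Contracting an edge at $u$ increases $j$, so these contractions disappear in the associated graded. Deleting $u$ and the leg leaves a graph of loop order $g+1-j<g$ with $j$ legs. The graded piece is thus the space of $\bS_j$-coinvariants of $\G_{g+1-j,\{1,\dots,j\}}(V')$, shifted up by one. Here $V'$ is the pullback of $V$ under gluing $u$ back in. By induction, this complex has no homology in degrees less than $1+(g+1-j)+j-2=g$.
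\end{proof}

\section{The homology of even graphs}\label{sec:even}
In this section $|N|$ is even and $|N|\geq2$. Let $\E_{g,N}\subset\G_{g,N}$ be the family of graphs whose vertices are all even, and put
\[
t(g,N)=g-1+\tfrac12|N|.
\]
By \eqref{equ:val}, a graph in $\E_{g,N}$ with $v$ vertices has defect $t(g,N)-v$. So $t(g,N)$ is the top degree, and it is attained by the four-valent graphs.

\begin{prop}\label{prop:even}
The family $\E_{g,N}$ vanishes below $t(g,N)$.
\end{prop}

We prove this by induction on $t=t(g,N)$. For $t=0$ there is nothing to show.

We first record a consequence of the statement. For a finite set $P$, let $\E^P_{g,N}$ be the family of graphs of type $(g,N\sqcup P)$ in which every vertex has even valence when the legs from $P$ are not counted.

\vspace{2mm}
{\bf Claim 1:} If $\E_{g,N}$ vanishes below $t(g,N)$, then $\E^P_{g,N}$ vanishes below $t(g,N)+|P|$.
\vspace{2mm}

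Indeed, consider a graph in $\E_{g,N}^{P\sqcup\{q\}}$. It is connected and $N\neq\emptyset$, so the vertex carrying $q$ has at least two half-edges that are not legs from $P\sqcup\{q\}$. Delete $q$, and erase this vertex if it becomes bivalent. The result lies in $\E^P_{g,N}$, and $q$ was attached to it at a point not interior to a leg from $P$. Hence $\E_{g,N}^{P\sqcup\{q\}}=(\E^P_{g,N})^+$, with $S=\emptyset$ and $Q=\{q\}$. Claim 1 follows from Lemma \ref{lem:point}.

A \emph{coloring} of a graph $\Gamma$ of type $(g,N)$ makes each $1$-cell red or black, in such a way that all legs are red and every vertex has an even number of red half-edges. The set of colorings is
\[
\Col(\Gamma)=\Big\{c\in H_1(\Gamma,N;\F_2)\ \Big|\ \text{the boundary of $c$ is }\sum_{n\in N}n\Big\}.
\]
This description is homotopy invariant, so the vector space $\R[\Col]$ with basis $\Col(\Gamma)$ is a local system. Under a contraction the remaining edges keep their colors.

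Fix a local system $V$ and set
\[
T=\G_{g,N}(V\otimes\R[\Col]).
\]
This is the complex of colored graphs with coefficients in $V$. The entirely red graphs span a subcomplex, which is $\E_{g,N}(V)$. Since $|N|\geq2$ we have $t\leq g+|N|-2$, and Proposition \ref{prop:all} gives
\begin{equation}\label{equ:T}
H_v(T)=0\qquad\text{for }v<t.
\end{equation}

\vspace{2mm}
{\bf Claim 2:} $H_v(T/\E_{g,N}(V))=0$ for $v\leq t$.
\vspace{2mm}

For a colored graph, let $K$ be the union of those components of the red subgraph that contain a leg. Red components without legs are not part of $K$. Let $p$ be the number of black half-edges at the vertices of $K$. As the graph is connected, it is entirely red if and only if $p=0$.

An edge that meets $K$ without lying in $K$ is black. The contraction of an edge $e$ which is not a tadpole therefore falls into one of five cases.
\begin{enumerate}
\item The edge $e$ lies in $K$. Then the Euler characteristic $\chi(K)$ and $p$ are unchanged.
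\item The edge $e$ is disjoint from $K$. Again $\chi(K)$ and $p$ are unchanged.
\item The edge $e$ is black with both endpoints on $K$. Two points of $K$ are identified, so $\chi(K)$ drops by one.
\item The edge $e$ joins $K$ to a vertex outside $K$ that has red half-edges. The red component $C$ of this vertex has no univalent vertices, so $\chi(C)\leq0$. It becomes part of $K$, and $\chi(K)$ changes by $\chi(C)-1<0$.
\item The edge $e$ joins $K$ to a vertex $w$ without red half-edges. Then $\chi(K)$ is unchanged and $p$ increases by $\val(w)-2\geq1$.
\end{enumerate}
The lexicographic order on the pairs $(-\chi(K),p)$ thus defines a finite filtration of $T/\E_{g,N}(V)$. In the associated graded only the contractions (1) and (2) remain.

Fix $p\geq1$ and label the black half-edges at $K$ by $1,\dots,p$. Cut the graph at a point of each of them. We obtain pieces of two kinds.
\begin{itemize}
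\item The \emph{inner} pieces are the components of $K$, with the black stubs as additional legs. They belong to families $\E^{P_j}_{g_j,N_j}$. The $N_j$ form a partition of $N$ into nonempty sets of even size, and $\sum_j|P_j|=p$.
\item The \emph{outer} pieces $R_1,\dots,R_m$, where $m\geq1$, are graphs of some loop orders $h_i$ with $p_i\geq1$ legs, and $\sum_ip_i=p$. A black edge with both endpoints on $K$, possibly a tadpole, gives a line. The piece $R_i$ is colored with all legs black, so its coloring is an element of $H_1(R_i;\F_2)$.
\end{itemize}
The contractions (1) and (2) are exactly the contractions within the pieces, and they preserve the types of the pieces. Conversely, take arbitrary members of the families $\E^{P_j}_{g_j,N_j}$, arbitrary graphs $R_i$ of the given types, and arbitrary classes in $H_1(R_i;\F_2)$. They glue to a colored graph, and cutting this graph returns the same data.

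The associated graded is therefore obtained, by taking direct sums and $\bS_p$-coinvariants, from complexes as in Lemma \ref{lem:prod}. The coefficient functor is
\[
V(\text{glued graph})\otimes\bigotimes_{i=1}^m\R[H_1(R_i;\F_2)].
\]
The edges that were cut contribute only a constant one-dimensional factor to the orientation.

It remains to count degrees. Comparing Euler characteristics gives
\[
g-1=\sum_j(g_j-1)+\sum_i(h_i-1)+p,
\]
and hence
\begin{equation}\label{equ:count}
\sum_jt(g_j,N_j)=t-\sum_{i=1}^m(h_i+p_i-1).
\end{equation}
There is no graph of loop order zero with one leg, so $h_i+p_i-1\geq1$ for every $i$. All the numbers $t(g_j,N_j)$ are nonnegative, so each of them is less than $t$. The induction hypothesis and Claim 1 thus apply to the inner pieces. By \eqref{equ:bound}, the family of all graphs of the type of $R_i$ vanishes below $h_i$. By Lemma \ref{lem:prod} and \eqref{equ:count} there is no homology in degrees less than
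\[
\sum_j\big(t(g_j,N_j)+|P_j|\big)+\sum_ih_i
=t-\sum_i(h_i+p_i-1)+p+\sum_ih_i=t+m.
\]
Since $m\geq1$, this proves Claim 2.

For $v<t$, both outer terms of the exact sequence
\[
H_{v+1}(T/\E_{g,N}(V))\to H_v(\E_{g,N}(V))\to H_v(T)
\]
are zero, by Claim 2 and \eqref{equ:T}. This proves Proposition \ref{prop:even}. \hfill\qed

\subsection{Keeping legs apart}
For $S\subset N$, let $\D^S_{g,N}\subset\E_{g,N}$ be the family of even graphs in which no vertex carries two legs from $S$. The complex $\D^S_{g,N}(V)$ is a quotient of $\E_{g,N}(V)$.

\begin{prop}\label{prop:apart}
If $S\neq N$, then $\D^S_{g,N}$ vanishes below $t(g,N)$.
\end{prop}
\begin{proof}
We use induction on $|S|$, for all $g$ and $N$ at once. For $|S|\leq1$ this is Proposition \ref{prop:even}. Otherwise write $S=S'\sqcup\{y\}$. There is an exact sequence of complexes
\[
0\to\bigoplus_{s\in S'}\mathsf Z_s(V)\to\D^{S'}_{g,N}(V)\to\D^S_{g,N}(V)\to0,
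\]
where $\mathsf Z_s$ consists of the graphs in $\D^{S'}_{g,N}$ in which $y$ and $s$ are attached to the same vertex.

This vertex carries no other leg from $S$. Delete $y$ and $s$, and erase the vertex if it becomes bivalent. This shows that
\[
\mathsf Z_s=\big(\D^{S'\setminus\{s\}}_{g,N\setminus\{y,s\}}\big)^+,
\]
formed with $P=\emptyset$, with $S'\setminus\{s\}$ in the role of $S$, and with $Q=\{y,s\}$. Note that $S'\setminus\{s\}$ is a proper subset of $N\setminus\{y,s\}$. By induction and Lemma \ref{lem:point}, $\mathsf Z_s$ vanishes below $t(g,N\setminus\{y,s\})+1=t(g,N)$. The same bound holds for $\D^{S'}_{g,N}$ by induction, and the long exact sequence finishes the proof.
\end{proof}

\section{The proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}
We drop the assumption that $|N|$ is even. For the line there is nothing to prove, so let $2g-2+|N|>0$.

\begin{prop}\label{prop:defect}
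If $N\neq\emptyset$, then the homology of $(\G_{g,N}(V),\partial_0)$ is concentrated in defect zero.
\end{prop}
\begin{proof}
The complex splits according to the number $o$ of odd vertices, and $|N|+o$ is even. Let $S=\{1,\dots,o\}$. Label the odd vertices by $S$ and attach a new leg to each of them. This is a bijection onto $\D^S_{g,N\sqcup S}$. Indeed, an even vertex with at most one leg from $S$ is still at least trivalent when that leg is removed.

The bijection preserves the defect. The contractions omitted in $\partial_0$ are exactly those that bring two legs from $S$ together. Hence our summand is $\D^S_{g,N\sqcup S}(V)_{\bS_o}$, with $V$ pulled back by forgetting the points labelled by $S$. Since $N\neq\emptyset$, Proposition \ref{prop:apart} applies. The homology lies in the top degree $t(g,N\sqcup S)$, which is the part of defect zero.
\end{proof}

Write $\G=\G_{g,N}(V)$. We will deduce Theorem \ref{thm:general} from the following property of chains $x\in\G$:
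\begin{equation}\label{equ:push}
\partial x\in F_0\quad\Longrightarrow\quad x\in F_0+\partial\G.
\end{equation}

\subsection{Graphs with legs}
For $N\neq\emptyset$ a stronger implication holds:
\begin{equation}\label{equ:push1}
\partial x\in F_1\quad\Longrightarrow\quad x\in F_0+\partial\G.
\end{equation}
Let $x_j$ be the component of $x$ of highest defect, and suppose that $j\geq1$. Then $\partial_0x_j$ is the component of $\partial x$ of defect $j+1\geq2$, so it is zero. By Proposition \ref{prop:defect} we have $x_j=\partial_0u$ with $u$ of defect $j-1$. The chain $x-\partial u$ lies in $F_{j-1}$ and has the same boundary as $x$. Repeating this step proves \eqref{equ:push1}.

\subsection{Graphs without legs}
Let $N=\emptyset$ and $g\geq2$. Let $\G'=\G_{g,\{y\}}(V)$, where $V$ is pulled back by forgetting the point $y$. We define maps
\[
\G\xrightarrow{\ \sigma\ }\G'\xrightarrow{\ \pi\ }\G.
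\]
The first is $\sigma(\Gamma)=\sum_w(\val(w)-2)\,\Gamma_w$, where $\Gamma_w$ has the leg attached at the vertex $w$. It is a chain map because $\val-2$ is additive under contraction.

The second deletes the leg, and gives zero if this creates a bivalent vertex. To see that it is a chain map, we need only consider a graph whose leg sits in the middle of an edge. Contracting either half of that edge and applying $\pi$ gives the same graph with the same coefficient in $V$, but with opposite signs. All other terms of the boundary are killed by $\pi$.

By \eqref{equ:val} we have $\pi\sigma=(2g-2)\,\mathrm{id}$. Adding a leg at a vertex raises the defect by at most one, and $\pi$ does not raise it.

Now let $x\in\G$ with $\partial x\in F_0$. Then $\partial\sigma x=\sigma\partial x\in F_1$. By \eqref{equ:push1} we can write $\sigma x=x'+\partial u$ in $\G'$, with $x'\in F_0$. Hence
\[
(2g-2)\,x=\pi x'+\partial\pi u,\qquad\pi x'\in F_0.
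\]
This proves \eqref{equ:push} for $N=\emptyset$ as well.

\subsection{Conclusion}
By \eqref{equ:push}, every cycle in $\G$ is homologous to a cycle in $F_0$, and such a cycle lies in $\M_{g,N}(V)$. Suppose next that $z\in\M_{g,N}(V)$ and that $z=\partial x$ in $\G$. By \eqref{equ:push} we may choose $x\in F_0$, and then $x\in\M_{g,N}(V)$. So the inclusion is bijective on homology, which is Theorem \ref{thm:general}.

For Theorem \ref{thm:main}, take $N=\emptyset$ and $V=\R$ or $V=\det H_1$. In the first case $\M_{g,\emptyset}(V)$ splits by the number of tadpoles along with $\G$, and we keep the summand without tadpoles. All complexes are finite dimensional. The annihilator $F_0^\perp$ is spanned by the graphs with a vertex of valence at least five. So the annihilator of $F_0\cap\partial^{-1}F_0$ is $F_0^\perp+\delta F_0^\perp$, which is the $g$-loop part of $I_d$. Dualizing and taking the product over $g$ proves Theorem \ref{thm:main}. \hfill\qed

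\section{Cubic and quartic polyvector fields}\label{sec:poly}
We prove Theorem \ref{thm:poly}. A graph acts on polyvector fields placed at its vertices. Each edge applies $\sum_k\partial/\partial x^k\otimes\partial/\partial\xi_k$ to its two endpoints, in both directions, and the results are multiplied. A directed edge uses one direction only. See \cite[section 2]{Wstable}.

For (1), fix a graph $\Gamma$ without tadpoles and multiple edges whose valences are three and four. Choose a pair of variables $x^e,\xi_e$ for every edge $e$, and place $x^e$ at one endpoint of $e$ and $\xi_e$ at the other. This puts a cubic or quartic monomial at every vertex. The constant term of $\gamma$ evaluated on these monomials is a nonzero multiple of the coefficient of $\Gamma$ in $\gamma$. All these coefficients therefore vanish, so $\gamma\in I_2$. But $I_2$ is acyclic by Theorem \ref{thm:main}.

For (2), give a monomial with $r$ factors the weight $r-2$. The Schouten bracket preserves the total weight. Let $C$ be the weight $w$ part of the Chevalley chain complex of the at least cubic polyvector fields on $\R^n$, and let $M\subset C$ be the subcomplex in question. Homology commutes with direct limits, so it suffices to show that $M\to C$ is a quasi-isomorphism when $n$ is large compared to $w$.

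The space $C$ is a finite dimensional representation of $GL(n)$, built from mixed tensors of order at most $3w$. By complete reducibility it suffices to prove the statement after applying the exact functors $(-\otimes U)_{GL(n)}$, where
\[
U=(\R^n)^{\otimes a}\otimes((\R^n)^*)^{\otimes b},\qquad a+b\leq3w.
\]
For large $n$, the two fundamental theorems of invariant theory identify $(C\otimes U)_{GL(n)}$ with a complex of directed graphs, as in \cite{K,Wstable}. These graphs may be disconnected and may have tadpoles. Their ends are labelled by the tensor factors of $U$, which fix the directions of the legs. The valence of a vertex is the polynomial degree of the corresponding polyvector field. Edges are odd, and the differential contracts an edge that is not a tadpole, regardless of its direction.

On every edge, replace the two directions by their average and their difference. An average behaves as an undirected edge, while a difference is killed by contraction. Label the difference edges and cut them into pairs of legs. Up to degree shifts and sign characters, this writes $(C\otimes U)_{GL(n)}$ as a direct sum of finite group coinvariants of tensor products of complexes $\G_{g,N}(\R)$. The valences are unchanged.

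Under this identification $(M\otimes U)_{GL(n)}$ is the kernel of $\partial_0$ in defect zero. On a tensor product, the terms of $\partial_0$ acting in different factors land in different direct summands, since they raise the defect of different factors. So the kernel is the tensor product of the complexes $\M_{g,N}(\R)$. The statement now follows from Theorem \ref{thm:general} and the K\"unneth formula. \hfill\qed

\section{Relation to other reductions of the graph complex}
Several smaller models of $\GC_d$ are known. One may discard graphs with a cut vertex \cite{CGV}. Up to known classes one may also discard graphs with multiple edges \cite{WZ}, and graphs that are not triconnected \cite{Wtri}. None of these reductions bounds the valence.

The closest earlier result is that of Andersson \cite{An}. He shows that the wheel with $2m+1$ spokes, $m\geq2$, is homologous to an explicit combination of $2^{m-2}$ graphs with three- and four-valent vertices. Theorem \ref{thm:main} gives such representatives for all classes and also controls the relations among them. It does not give closed formulas for the representatives.

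For $g=0$, Proposition \ref{prop:even} says that the homology of the complex of even trees lies in the top degree. This is known from the theory of Lie $k$-algebras and $k$-trees \cite{HW,TZ}. Our statement extends it to all loop orders.

Some of the tools come from earlier work. Graph complexes with coefficients in local systems, and the splitting of $\GC_d$ off the complex with one leg, are used by Turchin and Willwacher \cite{TW}. The deduction of Proposition \ref{prop:even} from a larger, highly connected complex follows the pattern of the ``bad simplex'' arguments in homological stability, see for example \cite{HV}.

\appendix
\section{A lemma on cut vertices}
The following is a variant of the cut vertex argument of Conant, Gerlits and Vogtmann \cite{CGV}. We use the notation from the proof of Proposition \ref{prop:all}.

\begin{lemma}\label{lem:cut}
For every local system $V$, the graphs with at least two branches span an acyclic subcomplex of $\G_{g,\{y\}}(V)$.
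\end{lemma}
\begin{proof}
There is only one leg, so the closure of every branch contains a cycle. A contraction can thus neither remove a branch nor merge two branches, and we have a subcomplex.

Let $\tau\subset\Gamma$ be the component containing the leg of the union of the leg and all separating edges. It is a rooted tree. Call the components of $\Gamma\setminus\tau$ \emph{blocks}. Each block is attached to a single vertex of $\tau$, because the edges of $\tau$ are separating. It is attached by at least two half-edges, because $\tau$ is maximal. A graph has at least two branches exactly when it has at least two blocks.

Filter by the number of vertices outside $\tau$. Contracting an edge not in $\tau$ lowers this number. In the associated graded only edges of $\tau$ are contracted, and the blocks stay fixed. Up to finite group coinvariants, we may thus consider the complex of rooted trees carrying fixed labelled blocks $B_1,\dots,B_r$, where $r\geq2$.

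Say that a graph is of the first kind if the vertex carrying $B_1$ carries nothing else except the $1$-cell leading towards the root. Since $r\geq2$, this $1$-cell is an edge $e$ and not the leg. All other graphs are of the second kind, and they span a subcomplex. The only contraction leading from the first kind to the second is that of $e$. It is a bijection between the two kinds, whose inverse moves $B_1$ to the tip of a new edge. It also induces isomorphisms on $V$. The complex is therefore the cone of an isomorphism.
\end{proof}

\end{document}
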